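\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathptmx}

\theoremstyle{plain}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{corollary}[theorem]{\sc Corollary}
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{lemma}[theorem]{\sc Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cO}{{\mathcal O}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\hh}{\hat h}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\reg}{reg}

\begin{document}

\title{On boundedness of semistable sheaves of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an asymptotically optimal form of the boundedness theorem for semistable sheaves on a smooth projective variety. The Castelnuovo--Mumford regularity of a strongly semistable torsion free sheaf is bounded in terms of its Chern classes, independently of its rank. The leading term of the bound is explicit, it is the same for all varieties and all characteristics, and it is attained on projective spaces.
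\end{abstract}

\maketitle

\section{Introduction}

Throughout, $X$ is a smooth projective variety of dimension $n\ge 2$ over an algebraically closed field, embedded by a very ample divisor $H$ of degree $d=H^n$. A coherent sheaf $E$ is $m$-regular if $H^i(X,E(m-i))=0$ for all $i>0$, and $\reg E$ is the least such $m$. Sheaves with a given Hilbert polynomial form a bounded family exactly when their regularity is bounded. So the boundedness theorem of Maruyama and Langer (see \cite[Theorem 1.1]{La4}) says that the regularity of a slope semistable torsion free sheaf is at most some function of its rank and its Chern classes. We remove the rank from this function and we find its growth, including the leading coefficient.

For real numbers $k_1,\dots,k_n\ge 0$ consider the conditions
\begin{equation}\label{cond}
|\ch_1(E)H^{n-1}|\le k_1,\qquad \ch_j(E)H^{n-j}\ge -k_j\quad (2\le j\le n),
\end{equation}
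and define
\begin{equation}\label{g}
g_1=k_1,\qquad g_j=\tfrac12\, g_{j-1}^2+k_j\quad (2\le j\le n).
\end{equation}
In positive characteristic a sheaf is \emph{strongly semistable} if all its Frobenius pullbacks are slope semistable. In characteristic zero this term just means slope semistable.

\begin{theorem}\label{main}
For every $\eta>0$ there is a constant $C$, depending only on $n$, $d$ and $\eta$, such that the following holds for all $k_1,\dots,k_n\ge 0$.
\begin{enumerate}
\item If $E$ is a strongly $H$-semistable torsion free sheaf on $X$, of any rank, which satisfies \eqref{cond}, then
$$\reg E\le (1+\eta)\,g_n+C.$$
\item If $H$ is a hyperplane in $X=\PP^n$, then some such sheaf has $\reg E\ge (1-\eta)\,g_n-C$.
\end{enumerate}
In positive characteristic the inequality in {\rm (1)} holds for all slope $H$-semistable torsion free sheaves satisfying \eqref{cond}, provided $C$ is also allowed to depend on the rank.
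\end{theorem}

Thus the theorem contains \cite[Theorem 1.1]{La4} in every characteristic. The dependence on the rank in its last sentence cannot be avoided (see Subsection \ref{charp}). Even the following qualitative consequence appears to be new.

\begin{corollary}\label{cor}
Fix numerical Chern classes $c_1,\dots,c_n$ on $X$. There is an integer $m$ such that all strongly $H$-semistable torsion free sheaves with these Chern classes, of all ranks, are $m$-regular.
\end{corollary}

Here the rank can be unbounded even among stable sheaves, as flat unitary bundles show. We prove a more general statement, which allows unstable sheaves and also bounds the higher Chern characters from above (Theorem \ref{general}). For reflexive sheaves we get a rank independent bound in terms of $k_1$ and $k_2$ alone (Theorem \ref{reflexive}).

Boundedness for fixed rank is due to Maruyama \cite{Ma2} in characteristic zero and to Langer \cite{La1} in general; a shorter proof is given in \cite{La4}. These proofs rest on the method of Mumford \cite{Mu} and Kleiman \cite{Kl}, which leads to polynomial bounds for the regularity that involve the rank. Effective bounds were studied by Elencwajg and Forster \cite{EF} for bundles on $\PP^n$ and by Langer \cite{La3} on surfaces. For ideal sheaves on $\PP^n$ the sharp bound is Gotzmann's \cite{Go}; see \cite{De} for an extension to subsheaves of split bundles. Our examples for (2) are the lexicographic ideals that are extremal in Gotzmann's theorem. So (1) says that, to first order, no strongly semistable sheaf on any smooth variety is worse than these ideals. Frobenius pullbacks were recently used to bound higher Chern characters by Sun \cite{Su} and, for $\ch_3$ of tilt-semistable objects in characteristic zero, by Li, Liu, Perry and Zhao \cite{LLPZ}.

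We reduce to characteristic $p$ and use induction on hyperplane sections. The usual estimate of $h^0(E(t))-\chi(E(t))$ has an error proportional to the rank. This error disappears if one replaces $E$ by its Frobenius pullbacks and passes to the limit. Two further steps are needed. The first one returns from the limit to $E$ at the cost of a factor $1+\eta$ (Proposition \ref{mumford}). The second one is a restriction theorem which loses only a factor close to $1$ in the discriminant (Theorem \ref{restriction}). We obtain it by iterating Langer's pencil argument from \cite[Theorem 3.1]{La1} until the discriminant almost stops decreasing. Bogomolov's inequality from \cite{La1} and the bound on sections from \cite{La2} are inputs, so this is not an independent proof of boundedness for fixed rank.

\section{Preliminaries}

\subsection{Conventions}

Extending the base field, we assume that it is uncountable. Smooth projective varieties of dimension at most $n$ and degree $d$, in all characteristics, form a bounded family over $\ZZ$ (see \cite[Corollaire 6.11]{Kl}). So we can fix an integer $\rho=\rho(n,d)\ge 1$ such that on each of them $\cO$ and $\omega$ are $\rho$-regular, and $T(\rho)$ and $\omega^{-1}(\rho)$ are globally generated.

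We fix $0<\eta<1$. The letter $C$ stands for positive constants that depend only on $n$, $d$ and $\eta$ and may change from line to line. We write $O(\eta)$ for $\eta$ times a constant depending only on $n$. We put $x_+=\max(x,0)$ and
$$v_j(E)=\ch_j(E)H^{n-j}.$$
If $E$ is torsion free and $D\in |H|$ is smooth, then $v_j(E_D)=v_j(E)$ for $j<n$.

In characteristic $p$ we denote by $F$ the absolute Frobenius morphism. For $q=p^e$ we set $E^{[q]}=(F^e)^*E$. On a smooth variety $F$ is flat, and $\ch_j(E^{[q]})=q^j\ch_j(E)$. Terms written $O(q)$ refer to $q\to\infty$ with all other data fixed.

\subsection{Semistability}

Let $Y$ be a smooth projective variety of dimension $n$. Slopes and semistability with respect to nef $\QQ$-divisors $(L_1,\dots,L_{n-1})$ with numerically nontrivial product are defined as in \cite[2.1]{La4}. The discriminant of a sheaf of rank $r$ is $\Delta=c_1^2-2r\ch_2$. We use the following results of Langer.

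\begin{theorem}\label{langer}
Let $G$ be a torsion free sheaf of rank $r$ on $Y$, in characteristic $p>0$.
\begin{enumerate}
\item[(a)] \cite[Theorem 2.7]{La1} For large $q$, the quotients of the Harder--Narasimhan filtration of $G^{[q]}$ with respect to $(L_1,\dots,L_{n-1})$ are strongly semistable.
\item[(b)] \cite[Theorem 3.2]{La1} If $G$ is strongly $(L_1,\dots,L_{n-1})$-semistable, then $\Delta(G)L_2\cdots L_{n-1}\ge 0$.
\item[(c)] \cite[Theorem 3.3]{La2} If $A$ is very ample and $G$ is $A$-semistable of slope $\mu$, then for some $c$ depending only on $r$ and $n$ we have
$$h^0(G)\le \frac{rA^n}{n!}\Big(\frac{\mu_+}{A^n}+c\Big)^n.$$
\item[(d)] \cite[Proposition 4.2]{La4} If $A$ is very ample and $T_Y(A)$ is globally generated, then $\mu_{\max,A}(F^*G)\le p\,\mu_{\max,A}(G)+(r-1)A^n$.
\end{enumerate}
\end{theorem}

Let $H$ be a nef divisor on $Y$ with $H^n=d>0$. For divisor classes $u,w$ we abbreviate $uwH^{n-2}$ to $uw$. By the Hodge index theorem this form has exactly one positive eigenvalue (see \cite[2.2]{La4}).

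Let $L$ be a nef $\QQ$-divisor with $LH>0$. An \emph{$L$-filtration} of a sheaf $E$ is a filtration of some $E^{[q]}$ whose quotients $A_i$ are nonzero, torsion free and strongly $(L,H,\dots,H)$-semistable. Their slopes need not be ordered. In characteristic zero we take $q=1$. Let $r_i$ be the rank of $A_i$. We call $\xi_i=c_1(A_i)/(qr_i)$ the \emph{class} of $A_i$ and we put $\mu_i=\xi_iH$. The invariants of the filtration are
\begin{equation}\label{inv}
\nu=\frac1d\sum r_i\mu_i^2,\qquad
\sigma=\frac12\sum r_i\xi_i^2-v_2(E)=\frac1{q^2}\sum\frac{\Delta(A_i)H^{n-2}}{2r_i}.
\end{equation}
They do not change if the filtration is pulled back by Frobenius. In characteristic $p$, Theorem \ref{langer}(b) and the Hodge index theorem give
\begin{equation}\label{bog}
0\le\sigma\le \tfrac12\nu-v_2(E).
\end{equation}
On a curve we put $\mu_i=\deg\xi_i$ and define only $\nu$.

\begin{lemma}\label{strong}
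Let $E$ be a sheaf of rank $r$ on $X$, in characteristic $p$, filtered with $H$-semistable torsion free quotients of ranks $r_i$ and slopes $\mu_i$. Then $E$ has an $H$-filtration with
$$\nu\le\frac1d\sum r_i\mu_i^2+\frac{r^3\rho^2d}{(p-1)^2}.$$
\end{lemma}

\begin{proof}
Apply Theorem \ref{langer}(a) to each quotient $G$. Iterating (d) with $A=\rho H$, for $G$ and for its dual, we see that the Harder--Narasimhan slopes of $G^{[q]}$, divided by $q$, differ from $\mu(G)$ by at most $r\rho d/(p-1)$. Their mean, weighted by the ranks, is $\mu(G)$. This gives the inequality.
\end{proof}

\subsection{Cohomology of Frobenius pullbacks}

In this subsection the characteristic is $p>0$. For a torsion free sheaf $E$ on $X$ and $t\in\RR$ we set
$$\hh^i(E,t)=\limsup_{q\to\infty}\frac{h^i(E^{[q]}(\lfloor qt\rfloor))}{q^n},\qquad
P_E(t)=\sum_{j=0}^n v_j(E)\frac{t^{n-j}}{(n-j)!},$$
and $x_E(t)=\hh^0(E,t)-P_E(t)$. By the Riemann--Roch theorem $q^{-n}\chi(E^{[q]}(\lfloor qt\rfloor))$ tends to $P_E(t)$. For any $H$-filtration of $E$, Theorem \ref{langer}(c) gives
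\begin{equation}\label{h0}
\hh^0(E,t)\le\frac d{n!}\sum r_i\Big(t+\frac{\mu_i}d\Big)_+^n.
\end{equation}
Let $D\in|H|$ be smooth with $E_D$ torsion free. Then $P_E'=P_{E_D}$, and $h^0(E^{[q]}(s))-h^0(E^{[q]}(s-1))$ is at most $h^0(E_D^{[q]}(s))$. Summing over $s$ and using Fatou's lemma for uniformly bounded functions, we get
\begin{equation}\label{integral}
x_E(t)\le \hh^0(E,0)-v_n(E)+\int_0^t x_{E_D}(u)\,du\qquad (t\ge0).
\end{equation}

The next lemma is essentially due to Arapura \cite[Section 3]{Ar}. It applies equally to smooth linear sections of $X$.

\begin{lemma}\label{arapura}
If $G$ is $m$-regular and $s\ge q(m+n\rho)$, then $G^{[q]}(s)$ and $G^{[q]}\otimes\omega_X(s)$ have no higher cohomology.
\end{lemma}

\begin{proof}
The map $H^0(G(m))\otimes\cO_X(-m)\to G$ is surjective, also on global sections in degrees $\ge m$. So its kernel is $(m+\rho)$-regular. Repeating this, we get a left resolution of $G$ whose $j$-th term, $j\ge0$, is a direct sum of copies of $\cO_X(-m-j\rho)$. Its Frobenius pullback is exact. After twisting by $\cO_X(s)$ or $\omega_X(s)$, the terms with $j<n$ have no higher cohomology.
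\end{proof}

\begin{lemma}\label{decrease}
Let $E$ be torsion free, let $D\in|H|$ be smooth and let $E_D$ be $m$-regular.
\begin{enumerate}
\item[(a)] $H^i(E(t))=0$ for $i\ge2$ and $t\ge m-i$. For $t\ge m$ the sequence $h^1(E(t))$ strictly decreases until it becomes zero, and then it stays zero.
\item[(b)] $H^i(E^{[q]}(s))=0$ for $i\ge 2$ and $s\ge q(m+n\rho)$. For $t\ge m+n\rho$ the function $\hh^1(E,t)$ is non-increasing and equal to $x_E(t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is Mumford's argument \cite[Lecture 14]{Mu}. For $s\ge q(m+n\rho)$, Lemma \ref{arapura} for $E_D$ shows that $H^i(E^{[q]}(s))\to H^i(E^{[q]}(s+1))$ is injective for $i\ge2$ and surjective for $i=1$. Together with Serre's vanishing this gives (b).
\end{proof}

\section{Regularity of semistable sheaves}

In Subsections \ref{sub-pol}--\ref{sub-comp} the characteristic is $p>0$.

\subsection{Change of polarization}\label{sub-pol}

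Consider an $L$-filtration on $(Y,H)$ with invariants $\nu,\sigma$, and a nef $\QQ$-divisor $M$ with $MH>0$. Pull the filtration back by a high power of Frobenius and insert the Harder--Narasimhan filtrations of its quotients with respect to $(M,H,\dots,H)$. By Theorem \ref{langer}(a) this gives an $M$-filtration, which we call the \emph{$M$-refinement}.

A quotient of class $\xi$ is replaced by quotients of ranks $r_i$ and classes $\xi+u_i$, where $\sum r_iu_i=0$. For a divisor class $\theta$ put $W(\theta)=\sum r_i(u_i\theta)^2$, the sum being over all quotients of the refinement. The invariants of the refinement are
\begin{equation}\label{change}
\nu'=\nu+\frac{W(H)}d,\qquad \sigma'=\sigma+\frac12\sum r_iu_i^2.
\end{equation}
The following inequality is a variant of the computation in the proof of \cite[Theorem 3.1]{La1}.

\begin{proposition}\label{pol}
If $L^2>0$, then
$$M^2\,W(L)+L^2\,W(M)\le 2\big((LM)^2-L^2M^2\big)(\sigma-\sigma').$$
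\end{proposition}

\begin{proof}
We can treat each quotient of the $L$-filtration separately. The numbers $u_iM$ decrease. By strong $L$-semistability the partial sums $\sum_{l\le i}r_l(u_lL)$ are non-positive, and the full sum is zero. Summation by parts gives $\sum r_i(u_iL)(u_iM)\le0$. By the Hodge index theorem the Gram determinant of $u_i,L,M$ is non-negative, that is,
$$M^2(u_iL)^2+L^2(u_iM)^2\le-\big((LM)^2-L^2M^2\big)u_i^2+2(LM)(u_iL)(u_iM).$$
Now multiply by $r_i$, sum over $i$ and use \eqref{change}.
\end{proof}

\subsection{A restriction theorem}

Take $a\ge0$ pencils in $|H|$ whose base loci are smooth of codimension $2$ and such that any collection of them meets transversally. Let $\pi:Y\to X$ be the fibre product of the blow ups of these base loci. This is a smooth subvariety of $X\times(\PP^1)^a$, which we call a \emph{model of $X$ of length $a$}. We write $H$ for $\pi^*H$. By Bertini's theorem, adding a general pencil gives a model $Y^+\to Y$ of length $a+1$, and the preimage $Y_D$ of a general $D\in|H|$ is a model of $D$. A model of a curve is the curve itself.

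An $H$-filtration on $Y$ pulls back to an $H$-filtration on a general $Y^+$, with the same invariants. Indeed, the equations $z_0,z_1$ of the new base locus form a regular sequence on each quotient $A$. In a chart, $Y^+\subset Y\times\PP^1$ is given by $z_1-wz_0=0$, and along the exceptional divisor $z_1-wz_0,z_0$ is a regular sequence on $A[w]$. So the pullback of $A$ is torsion free and agrees with the derived pullback. Slopes and strong semistability with respect to $H$ are preserved, since the exceptional divisor has $H$-degree zero.

\begin{theorem}\label{restriction}
Let $E$ be a torsion free sheaf on $X$ whose pullback to a model of length $a$ has an $H$-filtration with invariants $\nu,\sigma$. Let $N\ge2$ be an integer. Then every dense open subset of $|H|$ contains a smooth divisor $D$ such that the pullback of $E_D$ to some model of $D$ of length less than $a+N$ has an $H$-filtration with
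$$\nu'\le\nu+4N\sigma\qquad\text{and, if $n\ge3$,}\qquad \sigma'\le\Big(1+\frac3N\Big)\sigma.$$
\end{theorem}

\begin{proof}
Put $\tau=1/N$. We describe a step which either produces $D$, or replaces the model $Y$ and the $H$-filtration on it by new ones. The invariants $\nu_*,\sigma_*$ of the current filtration will always satisfy
\begin{equation}\label{current}
\sigma_*\le\sigma,\qquad \nu_*\le\nu+2N(\sigma-\sigma_*).
\end{equation}

Add a general pencil and pull the filtration back to $Y^+$. Let $f$ be the class of a fibre of the new map $Y^+\to\PP^1$, and let $M=(1-\tau)f+\tau H$. Then
$$H^2=Hf=HM=d,\qquad f^2=0,\qquad Mf=\tau d,\qquad M^2=\tau(2-\tau)d\ge\tau d.$$
Consider the $M$-refinement of an $H$-filtration, or the $H$-refinement of an $M$-filtration, and let $\delta$ be the amount by which it decreases $\sigma$. In both cases Proposition \ref{pol} gives
\begin{equation}\label{HM}
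\tau W(H)+W(M)\le 2d(1-\tau)^2\delta.
\end{equation}
So $\delta\ge0$ and $\nu$ increases by at most $2N\delta$. Thus such refinements preserve \eqref{current}.

Take the $M$-refinement of the current filtration. If $\delta>\tau\sigma$, we follow it by the $H$-refinement, replace $Y$ by $Y^+$ and start again. Since $\sigma_*\ge0$, this happens fewer than $N$ times.

So we reach a step with $\delta\le\tau\sigma$. For any class $u$ the Cauchy--Schwarz inequality gives
$$(1-\tau)^2(uf)^2=(uM-\tau\, uH)^2\le(1+\tau)\big((uM)^2+\tau(uH)^2\big).$$
Hence $W(f)\le4\tau d\sigma$ by \eqref{HM}. Now take the $f$-refinement of this $M$-filtration, and let $W'$ be the corresponding function. Proposition \ref{pol} gives $M^2W'(f)\le2\tau^2d^2\sigma$, so $W'(f)\le2\tau d\sigma$.

The two refinements together replace a quotient of class $\xi$ on $Y$ by quotients of ranks $r_i$ and classes $\xi+w_i$ on $Y^+$, with $\sum r_iw_i=0$. The displacements of the second refinement have mean zero within each quotient of the first one. Therefore, summing over all quotients,
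$$\sum r_i(w_if)^2=W(f)+W'(f)\le6\tau d\sigma.$$

The new quotients are strongly $(f,H,\dots,H)$-semistable. Since subsheaves on the generic fibre of $Y^+\to\PP^1$ extend to $Y^+$, all their Frobenius pullbacks are $H$-semistable on the generic fibre. Semistability is preserved by field extensions and it is open in families (see \cite[1.3 and 2.3]{HL} and \cite{Ma1}). So our filtration restricts to an $H$-filtration on a very general fibre. This fibre is the model $Y_D$ of a member $D$ of the pencil, and we can take $D$ in the given open set.

The divisor $Y_D$ has class $H$ on $Y$ and class $f$ on $Y^+$. Hence
$$\nu'=\nu_*+\frac1d\sum r_i(w_if)^2\le\nu+2N\sigma+6\tau\sigma\le\nu+4N\sigma.$$
If $n\ge3$, the Hodge index theorem on $Y_D$ gives
\[\sigma'=\sigma_*+\frac12\sum r_i(w_i|_{Y_D})^2\le\sigma+\frac1{2d}\sum r_i(w_if)^2\le(1+3\tau)\sigma.\qedhere\]
\end{proof}

\subsection{The first cohomology on surfaces}

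\begin{lemma}\label{surface1}
Let $Y$ be a smooth projective surface with a nef divisor $H$ such that $H^2>0$. Let $A$ be a strongly $H$-semistable torsion free sheaf of rank $r$ such that $L=c_1(A)/r$ is ample. Then
$$\limsup_{q\to\infty}\frac{h^1(A^{[q]})}{q^2}\le\frac{(HL)^2}{H^2L^2}\cdot\frac{\Delta(A)}{2r}.$$
\end{lemma}

\begin{proof}
The trivial $H$-filtration of $A$ has $\sigma=\Delta(A)/2r$. Its $L$-refinement has classes $L+u_i$. Apply Theorem \ref{langer}(c), for a very ample multiple of $L$, to the Frobenius pullbacks of its quotients and to their duals twisted by $\omega_Y$. By Serre duality
$$h^0(A^{[q]})+h^2(A^{[q]})\le q^2\sum r_i\frac{(L^2+u_iL)^2}{2L^2}+O(q)
=q^2\Big(\frac{rL^2}2+\frac{W(L)}{2L^2}\Big)+O(q).$$
We also have $\chi(A^{[q]})=q^2(\frac12rL^2-\sigma)+O(q)$. So the upper limit is at most $\sigma+W(L)/2L^2$. It remains to note that $H^2W(L)\le2((HL)^2-H^2L^2)\sigma$ by Proposition \ref{pol}.
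\end{proof}

\begin{proposition}\label{surface2}
Let $n=2$ and let $E$ be a torsion free sheaf whose pullback to a model $\pi:Y\to X$ of length $a$ has an $H$-filtration with invariants $\nu,\sigma$. There are positive integers $\gamma,c$, depending only on $a$, $d$ and $\eta$, such that
$$\hh^1(E,\gamma t)\le(1+\eta)\sigma\qquad\text{for all integers }\ t>c\sqrt{\nu-v_2(E)}.$$
\end{proposition}

\begin{proof}
Below, $c_1,c_2$ depend only on $a$ and $d$. The sheaf $\pi^*E$ is torsion free, so it is locally free at the generic points of the exceptional curves. Hence $E$ is locally free at the points that are blown up, and $v_2(\pi^*E)=v_2(E)$.

The formula $|u|^2=2(uH)^2/d-u^2$ defines a Euclidean norm on $N^1(Y)_\RR$, and $|uw|\le|u|\,|w|$. By \eqref{inv} we have $\nu-v_2(E)=\sigma+\frac12\sum r_i|\xi_i|^2$, so $|\xi_i|^2\le2(\nu-v_2(E))$ for all $i$.

Let $f_1,\dots,f_a$ be the fibre classes of the pencils. For an integer $\beta\ge1$ the divisor $M=\beta H+\sum f_l$ is ample. Since $K_Y=\pi^*K_X+aH-\sum f_l$, every irreducible curve $\Gamma\subset Y$ satisfies $-\Gamma^2\le2+K_Y\Gamma\le2+c_1H\Gamma$. Therefore $|\Gamma|\le c_2M\Gamma$, where we take $c_2\ge1$. So $c_2|\xi_i|M+\xi_i$ is nef, and $L_i=tM+\xi_i$ is ample whenever $t>c_2|\xi_i|$. For such $t$ we also have
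$$\Big|\frac{L_i}{t\beta}-H\Big|\le\frac{a\sqrt{2d}+1}{\beta}.$$
Hence we can fix $\beta$, depending only on $a,d,\eta$, so that $(HL_i)^2\le(1+\eta)H^2L_i^2$ for all $i$. Applying Lemma \ref{surface1} to the quotients of the induced $H$-filtration of $(\pi^*E)(tM)$, we get
$$\limsup_{q\to\infty}q^{-2}h^1\big(Y,(\pi^*E^{[q]})(qtM)\big)\le(1+\eta)\sigma.$$
Put $\gamma=\beta+a$. Then $\gamma H-M$ is the class of the exceptional divisor. So the direct image of $(\pi^*E^{[q]})(qtM)$ is a subsheaf of finite colength in $E^{[q]}(q\gamma t)$. Its $H^1$ surjects onto $H^1(E^{[q]}(q\gamma t))$, and by the Leray spectral sequence it injects into $H^1(Y,(\pi^*E^{[q]})(qtM))$. This proves the proposition.
\end{proof}

\subsection{Comparing a sheaf with its Frobenius pullbacks}\label{sub-comp}

Put $b=\rho+n+1$. The next lemma uses the familiar idea that Jacobians and discriminants are test elements (see \cite{LS} and \cite[Section 6]{HH}).

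\begin{lemma}\label{test}
There are sections $s_0,\dots,s_n\in H^0(\cO_X(b))$ without common zeros with the following property. For every $q=p^e$ there are a direct sum $S$ of $q^n$ line bundles $\cO_X(-a)$, $0\le a\le n$, and maps
$$\alpha_i:S\to F^e_*\cO_X,\qquad \beta_i:F^e_*\cO_X\to S(b)\qquad(0\le i\le n),$$
such that $\beta_i\alpha_i$ and $\alpha_i\beta_i$ are multiplications by $s_i$.
\end{lemma}

\begin{proof}
Let $\varphi:X\to\PP^n$ be a finite separable linear projection. It is flat, and its Jacobian divisor $J$ lies in $|K_X+(n+1)H|$. The bundle $F^e_*\cO_{\PP^n}$ is a direct sum of $q^n$ line bundles $\cO(-a)$ with $0\le a\le n$. So $S=\varphi^*F^e_*\cO_{\PP^n}$ has the required form, and up to isomorphism it does not depend on $\varphi$.

We claim that the natural map $S\to F^e_*\cO_X$ gives inclusions $S\subset F^e_*\cO_X\subset S(J)$. Over an affine open subset of $\PP^n$, let $\varphi$ correspond to $A\subset B$. Then our map is $B'=B\otimes_AA^{1/q}\to B^{1/q}$. By separability it is generically bijective, and hence injective. The dual of $B$ with respect to the trace form over $A$ is $B(J)$. By flat base change, the dual of $B'$ with respect to the trace form over $A^{1/q}$ is $B'(J)$. It contains $B^{1/q}$, because elements of $B^{1/q}$ have traces in $A^{1/q}$. This proves the claim.

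So every section $s$ of $\cO_X(bH-J)\subset\cO_X(b)$ gives a pair of maps as required. The bundle $\cO_X(bH-J)\simeq\omega_X^{-1}(\rho)$ is globally generated, and $\varphi$ can be chosen \'etale at any given finite set of points. Thus $s$ can be chosen nonzero at these points. We now choose the $s_i$ successively, each with its own projection, so that $s_i$ does not vanish identically on any component of the common zero locus of $s_0,\dots,s_{i-1}$.
\end{proof}

\begin{lemma}\label{band}
Let $s_0,\dots,s_n\in H^0(\cO_X(b))$ have no common zeros. Let $U,V$ be coherent sheaves with maps $\alpha_i:V(-b)\to U$ and $\beta_i:U\to V$ such that $\beta_i\alpha_i=s_i$. Assume that $H^j(V(t))=0$ for $j\ge2$ and $t\ge m$. Then for every integer $l\ge1$ we have
$$l\,h^1(V(t+b))\le(l+n)\,h^1(U(t))\qquad\text{for }\ t\ge m+\big(n+(2l)^{n+1}\big)b.$$
\end{lemma}

\begin{proof}
We view $\mathbf U=\bigoplus_tH^1(U(t))$ and $\mathbf V=\bigoplus_tH^1(V(t))$ as graded modules over the polynomial ring in $s_0,\dots,s_n$. Put $\fa_i=(s_0,\dots,s_i)$ and $\fa_{-1}=0$. Let $Q$ be the cokernel of the map of degree $b$
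$$\Phi:\mathbf U^{l+n}\to\mathbf V^l,\qquad \Phi(u_1,\dots,u_{l+n})_j=\sum_{i=0}^ns_i\beta_i(u_{i+j})\quad(1\le j\le l).$$
Let $Q^j\subset Q$ be the image of the first $j$ summands. For $v\in\mathbf V$ apply $\Phi$ to the vector whose only nonzero entry is $u_{i+j}=\alpha_i(v)$. The $j$-th entry of the result is $s_i^2v$, and the later entries lie in $\fa_{i-1}\mathbf V$. Hence $s_i^2Q^j\subset Q^{j-1}+\fa_{i-1}Q$. It follows that $\fa_i^{2l}Q\subset\fa_{i-1}Q$ for $0\le i\le n$. So $\fa_n^\lambda Q=0$ for $\lambda=(2l)^{n+1}$.

The Koszul complex of $s_0,\dots,s_n$ tensored with $V$ is exact. By our vanishing assumption it shows that $\mathbf V_t=\sum s_i\mathbf V_{t-b}$ for $t\ge m+nb$. So for $t\ge m+(n+\lambda)b$ we have $\mathbf V_t\subset\fa_n^\lambda\mathbf V$ and thus $Q_t=0$. For such $t$ the map $\mathbf U_t^{l+n}\to\mathbf V_{t+b}^l$ is therefore surjective.
\end{proof}

\begin{proposition}\label{mumford}
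Let $E$ be torsion free, let $D\in|H|$ be smooth and let $E_D$ be $m$-regular. Assume that $\hh^1(E,t_0)\le B$ for some integer $t_0\ge m+n\rho$. Then for $R=t_0+(1+\eta)B+C$ we have
$$\reg E\le R\qquad\text{and}\qquad x_E(t)\le(1+\eta)(R-t)_+\quad\text{for all }t\ge t_0.$$
\end{proposition}

\begin{proof}
Let $l=\lceil n/\eta\rceil$ and $c=(n+(2l)^{n+1})b$. By the projection formula $h^j(E(t)\otimes F^e_*\cO_X)=h^j(E^{[q]}(qt))$. By Lemmas \ref{decrease} and \ref{test} we can apply Lemma \ref{band}, with $t_0$ in place of $m$, to both pairs
$$(U,V)=(E\otimes F^e_*\cO_X,\ E\otimes S(b))\qquad\text{and}\qquad(U,V)=(E\otimes S,\ E\otimes F^e_*\cO_X).$$
For $t\ge t_0$, Lemma \ref{decrease}(a) gives $q^nh^1(E(t))\le h^1(E\otimes S(t))\le q^nh^1(E(t-n))$. Dividing by $q^n$ and letting $q\to\infty$, we obtain for all integers $t\ge t_0+c$
\begin{equation}\label{both}
h^1(E(t+2b))\le(1+\eta)\,\hh^1(E,t),\qquad \hh^1(E,t+b)\le(1+\eta)\,h^1(E(t-n)).
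\end{equation}

Recall that $x_E(t)=\hh^1(E,t)$ is non-increasing for $t\ge t_0$. Put $t_1=t_0+c+2b$. The first inequality in \eqref{both} gives $h^1(E(t_1))\le(1+\eta)B$. So by Lemma \ref{decrease}(a)
$$h^1(E(t))\le\big(t_1+(1+\eta)B-t\big)_+\qquad\text{for integers }t\ge t_1.$$
Hence $\reg E\le R$ for $R=t_1+(1+\eta)B+b+n+1$. For real $t\ge t_1+b+n$ the second inequality in \eqref{both} gives
$$x_E(t)\le(1+\eta)\,h^1(E(\lfloor t\rfloor-b-n))\le(1+\eta)(R-t)_+.$$
For $t_0\le t\le t_1+b+n$ we have $x_E(t)\le B\le R-t$.
\end{proof}

\subsection{Proof of the regularity bound}

Now the characteristic is arbitrary. Let $k_1,\dots,k_n\ge0$ and let $g_j$ be defined by \eqref{g}.

\begin{theorem}\label{general}
Let $E$ be a torsion free sheaf on $X$ which has an $H$-filtration with $\nu\le k_1^2$, and assume that $v_j(E)\ge-k_j$ for $2\le j\le n$. Then
$$\reg E\le(1+\eta)g_n+C\qquad\text{and}\qquad v_j(E)\le\tfrac12(1+\eta)\,g_{j-1}^2+C\quad(3\le j\le n),$$
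where $C$ depends only on $n$, $d$ and $\eta$.
\end{theorem}

\begin{proof}
It is enough to prove these inequalities with $O(\eta)$ in place of $\eta$. In Steps 1--3 the characteristic is $p>0$.

\smallskip
\emph{Step 1. Choice of linear sections.}
By \eqref{bog} the given filtration has $\sigma\le g_2$, and also $\nu\le2g_2$. Apply Theorem \ref{restriction} $n-1$ times with $N=\lceil1/\eta\rceil$. We get smooth linear sections $X=X_n\supset\dots\supset X_1$ with $\dim X_j=j$. By \cite[Corollary 1.1.14]{HL} we can arrange that each $E_j=E|_{X_j}$ is torsion free. The pullback of $E_j$ to a model of length at most $nN$ has an $H$-filtration with
\begin{equation}\label{flag}
\nu_j\le Cg_2\qquad\text{and, for $j\ge2$,}\qquad\sigma_j\le(1+O(\eta))g_2.
\end{equation}
The model is isomorphic to $X_j$ over the complement of a subset of codimension $2$. Extending the filtration from there by saturated subsheaves, we get an $H$-filtration of $E_j$ itself with the same ranks and slopes, hence with the same $\nu_j$. Write $x_j=x_{E_j}$. For $j\ge2$ we have $\sum r_i|\mu_i|^j\le(\sum r_i\mu_i^2)^{j/2}$. So \eqref{h0} gives
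\begin{equation}\label{crude}
\hh^0(E_j,0)\le Cg_2^{j/2}\qquad\text{and}\qquad x_2(t)\le\tfrac12\nu_2-v_2(E)\le Cg_2\quad\text{for all }t.
\end{equation}
On the curve $X_1$ we have $\mu_{\min}(E_1)\ge-\sqrt{d\nu_1}$ and $\deg\omega_{X_1}\le\rho d$. Hence $\reg E_1\le C(1+\sqrt{g_2})$ by Serre duality.

Put $I_j=\int_0^\infty x_j(t)_+\,dt$. We prove by induction on $j\ge2$ that
\begin{equation}\label{claim}
\reg E_j\le(1+O(\eta))g_j+C,\qquad I_j\le\tfrac12(1+O(\eta))g_j^2+C.
\end{equation}

\smallskip
\emph{Step 2. The case $j=2$.}
By Proposition \ref{surface2} and \eqref{flag} there is a positive integer $t_0$ such that
$$\reg E_1+n\rho\le t_0\le C(1+\sqrt{g_2})\qquad\text{and}\qquad\hh^1(E_2,t_0)\le(1+O(\eta))g_2.$$
So Proposition \ref{mumford} applies to $E_2$ with $R\le(1+O(\eta))g_2+C$. This bounds $\reg E_2$. Using \eqref{crude} on $[0,t_0]$, we also get
$$I_2\le Cg_2(1+\sqrt{g_2})+\tfrac12(1+\eta)R^2\le\tfrac12(1+O(\eta))g_2^2+C.$$

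\smallskip
\emph{Step 3. The case $j\ge3$.}
By \eqref{g} we have $g_2^{2^{j-2}}\le Cg_{j-1}^2$. Since $j/2<2^{j-2}$, \eqref{crude} implies that $\hh^0(E_j,0)\le\eta g_{j-1}^2+C$. So \eqref{integral} and the induction hypothesis give
\begin{equation}\label{xj}
x_j(t)\le\tfrac12(1+O(\eta))g_{j-1}^2-v_j(E)+C\qquad\text{for all }t\ge0.
\end{equation}
By Lemma \ref{decrease}(b) the left side is non-negative for large $t$. This proves the upper bound for $v_j(E)$.

The right side of \eqref{xj} is at most $B=(1+O(\eta))g_j+C$. Put $t_0=(\reg E_{j-1})_++n\rho$. Since $g_{j-1}\le\sqrt{2g_j}$, we have $t_0\le\eta g_j+C$. Moreover, $\hh^1(E_j,t_0)=x_j(t_0)\le B$. So Proposition \ref{mumford} applies to $E_j$ with $R\le(1+O(\eta))g_j+C$. The inequality $x_j(t)\le(1+\eta)(R-t)_+$ holds also for $0\le t\le t_0$, because there $R-t\ge B$. Hence $I_j\le\frac12(1+\eta)R^2$. This proves \eqref{claim}, and the theorem in characteristic $p$.

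\smallskip
\emph{Step 4. Characteristic zero.}
Spread out $X$, $H$, $E$ and the filtration over a finitely generated subring of the base field. After localizing it we can assume that everything is flat, that the geometric fibres are smooth varieties on which $H$ is very ample, and that the quotients of the filtration are torsion free and semistable on them (see \cite{Ma1}). The numbers $v_j$ are constant in the family. There are closed points of arbitrarily large characteristic $p$. By Lemma \ref{strong}, the reduction of $E$ at such a point has an $H$-filtration with $\nu\le k_1^2+o(1)$ as $p\to\infty$. The $g_j$ are continuous in $k_1$ and $C$ does not depend on $p$. So for large $p$ the reduction satisfies the required inequalities with $C+1$ in place of $C$. By semicontinuity of cohomology, so does $E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{cor}]
If $E$ is strongly semistable of rank $r$, then its trivial filtration is an $H$-filtration with $\nu=v_1(E)^2/(rd)\le k_1^2$. So (1) follows from Theorem \ref{general}. If $E$ is only semistable, Lemma \ref{strong} gives an $H$-filtration with $\nu\le k_1^2+r^3\rho^2d$. This adds a constant to $g_2$, and so it replaces $g_n$ by a number which is at most $(1+\eta)g_n+C'$, with $C'$ depending on $n,d,\eta$ and $r$. This proves the last assertion. Part (2) is Proposition \ref{sharp} below. The corollary follows from (1), because for $j\ge1$ the class $\ch_j$ is a polynomial in $c_1,\dots,c_j$ that does not involve the rank.
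\end{proof}

\subsection{Reflexive sheaves}

For fixed rank, boundedness of reflexive sheaves needs only the first two Chern classes (see \cite[Theorem 4.4]{La1}). This remains true uniformly in the rank.

\begin{theorem}\label{reflexive}
Let $E$ be a reflexive sheaf on $X$ which has an $H$-filtration with $\nu\le k_1^2$, and assume that $v_2(E)\ge-k_2$. Then $\reg E\le C(1+g_2)^{2^{n-2}}$, where $C$ depends only on $n$ and $d$.
\end{theorem}

\begin{proof}
Take $\eta=1/2$. Reflexivity spreads out, so as in Step 4 we can assume that the characteristic is $p$. Steps 1 and 2 use only $k_1$ and $k_2$, and by \cite[Corollary 1.1.14]{HL} we can choose the $X_j$ so that all $E_j$ are reflexive. Then $E_2$ is locally free. Taking annihilators, we get an $H$-filtration of $E_2^*$ with the same $\nu_2$, and $v_2(E_2^*)=v_2(E)$. By Theorem \ref{general} both $E_2$ and $E_2^*$ have regularity at most $C(1+g_2)$. By Lemma \ref{arapura} and Serre duality there is an integer $0<T\le C(1+g_2)$ such that $H^1(E_2^{[q]}(s))=0$ for $|s|\ge qT$.

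Put $y_j=\limsup_q q^{-j}\sup_sh^1(E_j^{[q]}(s))$ and $m_j=(\reg E_j)_+$. For $|s|\le qT$, Theorem \ref{langer}(c) and Serre duality bound $h^0+h^2$ of $E_2^{[q]}(s)$ by $\sum r_i(sd+q\mu_i)^2/2d+O(q)$. Subtracting the Euler characteristic, we get $y_2\le\frac12\nu_2-v_2(E)\le Cg_2$.

For $j\ge3$ the sheaf $E_j^{[q]}$ is reflexive, so $H^1(E_j^{[q]}(s))=0$ for $s\ll0$. Hence
$$h^1(E_j^{[q]}(s))\le\sum_{u\le s}h^1(E_{j-1}^{[q]}(u)).$$
By induction the terms of this sum vanish for $u\le-qT$. By Lemma \ref{arapura} they vanish for $u\ge q(m_{j-1}+n\rho)$. Together with Proposition \ref{mumford} this gives
$$y_j\le(T+m_{j-1}+n\rho)\,y_{j-1},\qquad m_j\le m_{j-1}+2y_j+C.$$
By induction $y_j$ and $m_j$ are at most $C(1+g_2)^{2^{j-2}}$.
\end{proof}

We do not know whether the exponent in Theorem \ref{reflexive} is optimal for $n\ge3$.

\section{Appendix: sharpness of the bound}

\subsection{Lexicographic ideals}

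\begin{proposition}\label{sharp}
For all $k_1,\dots,k_n\ge0$ there is a nonzero ideal sheaf $I$ on $\PP^n$ which satisfies \eqref{cond} and has a quotient $\cO_\ell(-m)$, where $\ell$ is a line and $m\ge(1-\eta)g_n-C$. In particular, $\reg I\ge(1-\eta)g_n-C$.
\end{proposition}

\begin{proof}
Let $z_0,\dots,z_n$ be homogeneous coordinates. Given integers $0=m_0\le m_1\le\dots\le m_n$, put $w_j=\prod_{i=1}^jz_i^{m_i-m_{i-1}}$. Let $I$ be generated by $z_1w_1,\dots,z_{n-1}w_{n-1},w_n$, and let $\Lambda_j=\{z_1=\dots=z_{j-1}=0\}$. Adding the generators one at a time, we filter $I$ with quotients $\cO_{\Lambda_j}(-m_j-1)$ for $j<n$, followed by $\cO_{\Lambda_n}(-m_n)$. Since $\Lambda_n$ is a line, $I(t)$ is not globally generated for $t<m_n$, and so $\reg I\ge m_n$. The filtration also gives
\begin{equation}\label{chI}
1-\ch(I)=\sum_{j=1}^n(1-e^{-H})^{j-1}\big(e^{-m_{j-1}H}-e^{-m_jH}\big).
\end{equation}

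Define $\lambda<1$ by $\lambda^{3^n}=1-\eta$. Let $K_1$ be large in terms of $n$ and $\eta$, and put $K_j=K_{j-1}^2/(1-\lambda)$. If $g_n<K_n$ we take $I=\cO_{\PP^n}$. Otherwise let $j_0$ be the least index with $g_{j_0}\ge K_{j_0}$, and set
$$m_j=0\quad(j<j_0),\qquad m_j=\lfloor\lambda^{3^j}g_j\rfloor\quad(j\ge j_0).$$
Since $K_1$ is large, $g_j\ge K_1$ for $j\ge j_0$ and the sequence $m_j$ is non-decreasing. We have $m_n\ge(1-\eta)g_n-1$, so it remains to check \eqref{cond}.

By \eqref{chI} we have $v_j(I)=0$ for $1\le j<j_0$, and $0\le-v_{j_0}(I)=m_{j_0}\le\lambda g_{j_0}\le k_{j_0}$. The last inequality is clear if $j_0=1$; otherwise it follows from $g_{j_0-1}^2<K_{j_0-1}^2\le(1-\lambda)g_{j_0}$.

Let $l>j_0$. For $j\le l-2$, the coefficient of $H^l$ in the $j$-th term of \eqref{chI} is $O(m_j^{l-j+1})$, with a constant depending only on $n$. This is $O(g_{l-1}^{3/2})$, because $m_j\le g_j$ and $g_i\le\sqrt{2g_{i+1}}$ for all $i$. Adding the terms with $j=l-1$ and $j=l$, we get
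$$-v_l(I)=m_l-\tfrac12m_{l-1}^2+O(g_{l-1}^{3/2})
\le k_l-\tfrac12\big(\lambda^{2\cdot3^{l-1}}-\lambda^{3^l}\big)g_{l-1}^2+O(g_{l-1}^{3/2}).$$
This is at most $k_l$ when $K_1$ is large.
\end{proof}

\begin{remark}
If $k_1=0$, the sheaves $I\oplus\cO^{\oplus(r-1)}$ give examples of every rank $r$. On an arbitrary $X$ one can pull back, by a finite linear projection, the ideal constructed for $k_1/d,\dots,k_n/d$. The pullback satisfies \eqref{cond} and it has a quotient $\cO(-m)$ on a curve. So on every $X$ the bound of Theorem \ref{main} is optimal up to a factor depending only on $n$ and $d$.
\end{remark}

\subsection{Semistable sheaves in positive characteristic}\label{charp}

Corollary \ref{cor} fails in characteristic $p$ for sheaves that are only slope semistable. Let $p$ be odd. By \cite{Ra} there is a smooth projective surface with an ample divisor $L$ and a non-split extension
$$0\to\cO\to V\to\cO(L)\to0.$$
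A well-known argument of Mumford shows that $V$ is $L$-semistable. Namely, a saturated destabilizing subsheaf would have the form $\cO(L-\Gamma)$, with $\Gamma$ effective and $0<L\Gamma<L^2/2$. Then $0=c_2(V)\ge(L-\Gamma)\Gamma$, so $(L\Gamma)^2\ge L^2\,\Gamma^2\ge L^2\,(L\Gamma)$, a contradiction.

By \cite{BG} there is a finite separable cover $\varphi$ of this surface by a smooth surface $X$ with $\varphi^*L\sim2L'$. Let $H$ be a very ample multiple of $L'$. The bundle $V'=(\varphi^*V)(-L')$ is $H$-semistable, with $c_1=0$ and $c_2=-L'^2<0$. Let $Z$ consist of $lL'^2$ points on a smooth curve in $|H|$. Then $V'^{\oplus l}\oplus I_Z$ is slope $H$-semistable and its Chern classes are numerically trivial. Its regularity is at least $lL'^2/H^2$, which is unbounded as $l$ grows.

\end{document}
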